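\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\real}{{\mathbb R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pf}{\noindent{\bf Proof}\hspace{.1in}}
\newcommand{\qed}{\hfill$\square$\medskip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}

\title{Oka principle for harmonic maps from open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that any continuous map from a non-compact Riemannian manifold of dimension at least $3$ to a closed Riemannian manifold $N$ is homotopic to a harmonic map, provided that $N$ is negatively curved along one closed geodesic which satisfies a generic condition. We also prove the Runge approximation theorem for such maps. The topology of $N$ is arbitrary: on any closed manifold of dimension at least $2$, the metrics with this property form a $C^2$-open and $C^1$-dense set. We obtain the same results for all conformally compact targets.
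\end{abstract}

\section{Introduction}

Let $M$ and $N$ be connected Riemannian manifolds. Let $u:M\to N$ be a smooth map, and let $\tau(u):=\Tr\nabla du$ denote its tension field, which is a section of $u^*TN$. The map $u$ is called harmonic if
\[
 \tau(u)=0.
\]
The basic existence problem, which goes back to Eells and Sampson \cite{ES}, asks whether a given homotopy class of maps contains a harmonic map. They proved that it does if $M$ and $N$ are closed and $N$ has non-positive sectional curvature.

For other targets, the answer is negative in general. According to Eells and Wood \cite{EW}, there is no harmonic map $T^2\to S^2$ of degree one, whatever the metrics are. If $\dim M\geq 3$, the infimum of the energy in a non-trivial class is often $0$ (see White \cite{White}). The min-max method of Karpukhin and Stern \cite{KS} gives non-constant stationary harmonic maps to many targets, but it does not prescribe the homotopy class. Prescribed classes have been represented by adapting the metric of $M$ to the class, as in Eells-Ferreira \cite{EF}, or by using symmetry, as in the recent works \cite{FHW,Zhang} on self-maps of round spheres.

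In this paper, we study the problem when $M$ is non-compact. The fundamental result in this case is the following.

\begin{thm}[Schoen-Yau \cite{SY1}]
Suppose that $M$ is complete, and that $N$ is closed with non-positive sectional curvature. Then, for any map $u_0:M\to N$ of finite energy, there exists a harmonic map which is homotopic to $u_0$ on each compact subset.
\end{thm}

Li-Tam \cite{LT}, Ding-Wang \cite{DW} and Yang \cite{Yang} replaced the finiteness of the energy with conditions on $\tau(u_0)$ and on the geometry of $M$. The target still has non-positive curvature in these works, and in particular it is aspherical.

One can hope for much more if no condition is imposed at infinity. By the theorem of Lax \cite{Lax} and Malgrange \cite{Malgrange}, harmonic functions on any non-compact $M$ have the Runge approximation property. The Oka principle of Grauert and Gromov gives both approximation and existence in each homotopy class, for holomorphic maps from Stein manifolds to suitable complex manifolds (see \cite{FL,Gromov}). Non-linear Runge theorems were also proved by Donaldson \cite{Donaldson} for instantons and by Gournay \cite{Gournay} for pseudo-holomorphic curves, by grafting many small bubbles. However, we do not know any earlier result of this kind for harmonic maps from arbitrary non-compact manifolds of dimension at least $3$ to a target which is not aspherical.

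We call a closed geodesic {\em negative} if all the sectional curvatures of $N$ are negative at its points. We call it {\em twisted} if its Jacobi fields satisfy an open and dense condition (Definition \ref{df;twisted}), which is automatic if $\dim N=2$. A compact subset $K\subset M$ is called {\em Runge} if $M\setminus K$ has no relatively compact component. We shall prove the following theorem.

\begin{thm}[Theorem \ref{thm;main}, Proposition \ref{prop;cc}]
\label{thm;intro}
Let $N$ be either a closed Riemannian manifold with a twisted negative closed geodesic, or a conformally compact manifold, with $\dim N\geq2$. Let $M$ be any non-compact Riemannian manifold with $\dim M\geq 3$. Then, any continuous map $u_0:M\to N$ is homotopic to a harmonic map $u$. If $u_0$ is harmonic near a Runge compact subset $K$, we can take $u$ arbitrarily close to $u_0$ on $K$.
\end{thm}

Here, $M$ need not be complete or of finite topological type. In the first case, nothing is assumed on $N$ outside a neighbourhood of one closed curve. For example, $N$ can be a $2$-sphere shaped like a dumbbell. This leads to the following consequence.

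\begin{cor}[Corollary \ref{cor;dense}]
On any closed manifold of dimension at least $2$, the conclusion of Theorem {\rm\ref{thm;intro}} holds for a $C^2$-open and $C^1$-dense set of metrics.
\end{cor}

For the proof, we regard the tension field as an external force, and we push its support to infinity along an exhaustion of $M$. There are three steps.

First, we remove a force which pulls the map toward a point of a nearby negative geodesic $\gamma$ (\S\ref{ss;removal}). We concentrate the force on a thin connected set, on which we replace the map with $\gamma\circ H$ for a harmonic function $H$ with very large gradient. We then solve the Dirichlet problem in a tube around $\gamma$, and we compare the solution with this model. The large gradient acts as a potential which holds the solution on $\gamma$.

Second, we show that a force can be carried along the geodesic of $N$ in whose direction it points (\S\ref{ss;transport}). This needs no curvature condition, and the geodesic may have conjugate points. Each short step concentrates the force on a thinner set and ends with an exact solution, so that no estimate has to be uniform in the steps.

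Third, the directions of the removable forces form an open subset of $TN$, which is convex in each fibre and invariant under the backward geodesic flow. Because the flow preserves the Liouville measure, it turns out to be the whole of $TN$ (\S\ref{ss;cones}).

Several ingredients come from elsewhere. We use Hamilton's solution of the Dirichlet problem \cite{Hamilton}, and the second variation of the distance between two maps as in Schoen-Yau \cite{SY2}. The replacement of a distributed term by small sets of suitable capacity is an idea from homogenization \cite{CM}. The norms in \S\ref{ss;transport} are a version of those of Taubes \cite{Taubes}, which were also used in \cite{Donaldson,Gournay}. The use of recurrence to reverse a drift is familiar in control theory \cite{Lobry}.

\begin{rem}
We do not solve the problem for every closed target. In particular, our method does not apply to round spheres. It does not apply to $\dim M=2$ either, because we use that curves in $M$ have capacity zero. We obtain no bound for the energy of the harmonic maps.
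\end{rem}

\section{Oka principle for harmonic maps}

\subsection{Assumption on the target space}

Let $N$ be a connected complete Riemannian manifold of dimension $n\geq 2$. A unit speed geodesic $\gamma:\real\to N$ is called a {\em negative line} if there exist $r,\kappa_1,\kappa_2>0$ such that the sectional curvatures lie in $[-\kappa_2^2,-\kappa_1^2]$ on the $2r$-neighbourhood of $\gamma(\real)$. It need not be injective or minimizing. A negative closed geodesic is a periodic negative line.

For a vector $e\perp\gamma'(0)$ and $s>0$, let $J_{e,s}$ denote the Jacobi field along $\gamma$ determined by $J_{e,s}(0)=e$ and $J_{e,s}(s)=0$.

\begin{df}
\label{df;twisted}
A negative closed geodesic $\gamma$ is called twisted if, for some choice of the origin $\gamma(0)$, there exist $e$ and $s_1,\ldots,s_n>0$ such that the vectors $J'_{e,s_i}(0)$ are affinely independent in $\gamma'(0)^{\perp}$.
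\end{df}

If $n=2$, this always holds, because $|J'_{e,s}(0)|\to\infty$ as $s\to0$ for $e\neq 0$.

\begin{assumption}
\label{assumption;N}
One of the following holds.
\begin{description}
\item[(I)] $N$ has finite volume, and it has a twisted negative closed geodesic.
\item[(II)] There exists a non-empty subset $N_1\subset N$, whose complement has finite volume, such that each point of $N_1$ lies on $n$ negative lines with linearly independent tangent vectors.
\end{description}
\end{assumption}

We shall discuss both cases in \S\ref{section;examples}.

\subsection{Statement}

We shall prove the following theorem in \S\ref{ss;review}--\ref{ss;proof}.

\begin{thm}
\label{thm;main}
Suppose that $N$ satisfies Assumption {\rm\ref{assumption;N}}. Let $M$ be a connected non-compact Riemannian manifold without boundary, with $\dim M\geq3$. Let $K\subset M$ be a Runge compact subset, which may be empty. Let $u_0:M\to N$ be a continuous map which is harmonic near $K$. Then, for any $\epsilon>0$, there exists a harmonic map $u:M\to N$ such that
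\begin{itemize}
\item $u$ is homotopic to $u_0$,
\item $d(u,u_0)<\epsilon$ on $K$.
\end{itemize}
\end{thm}

In the following, maps and sections are smooth unless otherwise stated, and $\Delta=\operatorname{div}\operatorname{grad}$. A {\em ball} in a source manifold means a smoothly embedded closed ball of full dimension. The interior of a set $D$ is denoted by $D^{\circ}$. A homotopy $u_t$ is called {\em $\epsilon$-small on $K$} if $d(u_t,u_0)<\epsilon$ on $K$ for all $t$.

\subsection{Review of the Dirichlet problem for harmonic maps}
\label{ss;review}

\subsubsection{Linear approximation and regularity}

Let $L$ be an operator of the form $\Delta+(\mbox{lower order terms})$ on a vector bundle over a connected Riemannian manifold $X$. According to Aronszajn \cite{Aronszajn}, a solution of $LV=0$ which vanishes on a non-empty open subset is $0$. The same holds for the adjoint of $L$. Hence, the following theorem is available.

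\begin{prop}[Lax \cite{Lax}, Malgrange \cite{Malgrange}]
\label{prop;LM}
Suppose that $X$ is non-compact, and that $K\subset X$ is a Runge compact subset. Then, any solution of $LV=0$ near $K$ is a uniform limit on $K$ of solutions on $X$.
\end{prop}

We also use the following standard facts (see \cite[Chapter 8]{LU} and \cite{GH}).
\begin{itemize}
\item In a coordinate system of $N$, a continuous $H^1$-solution of $\tau(w)=g$ on a compact manifold with boundary is smooth up to the boundary, if $g$ and the boundary values are smooth.
\item Harmonic maps which are sufficiently $C^0$-close to a fixed smooth map satisfy uniform interior $C^k$-estimates for each $k$. They satisfy uniform $C^2$-estimates near any boundary component on which their values are bounded in $C^3$.
\end{itemize}
In particular, a locally uniform limit of harmonic maps is harmonic.

\subsubsection{The tube around a negative line}
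\label{sss;tube}

Let $\gamma$ be a negative line. It has no focal point within distance $2r$. Hence, we can pull back the metric of $N$ by the exponential map to the open normal disc bundle of radius $2r$ over $\real$. Let $\psi$ denote the norm on the fibres. It is the distance to the zero section, which is also denoted by $\gamma$, and it is a convex function. We set $N_{\gamma}:=\{\psi\leq r\}$.

The space $N_{\gamma}$ is complete, simply connected and locally convex, with negative curvature. By the Cartan-Hadamard theorem \cite[II.4.1]{BH}, it is a CAT(0) space. Any $p,q\in N_{\gamma}$ are joined by a unique geodesic $[0,1]\to N_{\gamma}$. Its initial vector $\log_pq$ is smooth in $(p,q)$, and $\log_p$ is $1$-Lipschitz. For maps to $N_{\gamma}$, the distance $d$ is measured in $N_{\gamma}$.

\begin{prop}
\label{prop;Dirichlet}
Let $\Omega$ be a connected compact Riemannian manifold with non-empty boundary. Any map $\partial\Omega\to N_{\gamma}^{\circ}$ has a harmonic extension $\Omega\to N_{\gamma}^{\circ}$. Two harmonic maps $w,w':\Omega\to N_{\gamma}^{\circ}$ satisfy $\sup_{\Omega}d(w,w')=\sup_{\partial\Omega}d(w,w')$.
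\end{prop}
\pf
According to Hamilton \cite{Hamilton}, the Dirichlet problem is solvable in each relative homotopy class if the target is compact, has non-positive curvature, and has convex boundary. We apply it to the contractible set $\{\psi^2+\epsilon\, d(\cdot,\gamma(0))^2\leq r'^2\}$, which contains the boundary values for suitable $r'<r$ and $\epsilon>0$. The second claim holds because $d(w,w')$ is subharmonic.
\qed

\begin{lem}
\label{lem;distance}
Let $v,w:\Omega\to N_{\gamma}^{\circ}$ be maps such that $w$ is harmonic. We set $\rho:=d(v,w)$ and $\xi:=\log_vw$. Then, almost everywhere,
\begin{equation}
\label{eq;distance}
 \tfrac12\Delta\rho^2\geq|\nabla\rho|^2-\langle\xi,\tau(v)\rangle.
\end{equation}
Suppose that $v=\gamma\circ H$ for a function $H$. Then, the component $\xi^{\perp}$ of $\xi$ normal to $\gamma$ satisfies $|\xi^{\perp}|\leq\psi(w)$, and we can add $\omega(\rho)\psi(w)^2|\nabla H|^2$ to the right hand side of {\rm(\ref{eq;distance})}. Here, $\omega$ is a positive continuous function on $[0,\infty)$ depending only on $\kappa_1,\kappa_2$.
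\end{lem}
\pf
Let $X_0,X_1$ be tangent vectors at $v$ and $w$. Let $J$ be the Jacobi field with these end values along the geodesic from $v$ to $w$. The Hessian of $d^2/2$ at $(X_0,X_1)$ is the index form of $J$. The tangential part of $J$ contributes $d\rho(X_0,X_1)^2$. The normal part $J_1$ contributes at least
\[
 \int_0^1\bigl(|J_1'|^2+\kappa_1^2\rho^2|J_1|^2\bigr)\geq\kappa_1\rho\tanh(\kappa_1\rho)\,|J_1(0)|^2.
\]
We obtain (\ref{eq;distance}) by the chain rule.

Suppose that $v=\gamma\circ H$. For $X_0=\gamma'$, we have $|J_1(0)|=|\xi^{\perp}|/\rho$. Because $\log_v$ is $1$-Lipschitz and maps $\gamma$ to the line $\real\gamma'$, we have $|\xi^{\perp}|\leq\psi(w)$. Let us consider the curve $t\mapsto\exp_v(\xi-(1-t)\xi^{\perp})$ $(0\leq t\leq 1)$, which starts on $\gamma$. By the Rauch comparison theorem, its speed is at most $e^{\kappa_2\rho}|\xi^{\perp}|$ as long as it stays in $N_{\gamma}$. It either reaches $w$ or meets $\{\psi=r\}$. In both cases, $\psi(w)\leq e^{\kappa_2\rho}|\xi^{\perp}|$. Hence, we can take $\omega(\rho)=\kappa_1\rho^{-1}\tanh(\kappa_1\rho)e^{-2\kappa_2\rho}$.
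\qed

\subsection{Preliminary for perturbation}
\label{ss;perturbation}

Let $Y$ be a connected closed Riemannian manifold of dimension $m\geq3$. A {\em force} is a smooth family of vectors $f(x,p)\in T_pN$ for $(x,p)\in Y\times N$. For $u:Y\to N$, let $f(u)$ denote the section $x\mapsto f(x,u(x))$ of $E:=u^*TN$. Any section $\theta$ of $E$ is equal to $f(u)$ for a force which vanishes for $x\notin\supp\theta$. If a force is given only near the graph of $u$, we extend it by using a cut-off function.

Suppose that $\tau(u)=F(u)$ for a force $F$. For small sections $V$ of $E$, we set
\begin{equation}
\label{eq;F}
 \cF(V):=(d\exp_u)_V^{-1}\bigl(\tau(\exp_uV)-F(\exp_uV)\bigr)=LV+\cN(V).
\end{equation}
Here, $L$ is the linearization, which is of the form $\Delta+(\mbox{lower order terms})$. The remainder $\cN(V)$ is a smooth function of $(x,V,\nabla V)$. As a map $C^1\to C^0$, it vanishes at $0$ together with its derivative.

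Fix $s>m$ and a non-empty open subset $Z_0\subset Y$. The operator $L:W^{2,s}\to L^s$ is Fredholm. By the unique continuation for its adjoint, its image has a finite dimensional complement $\mathcal Z\subset C_c^{\infty}(Z_0,E)$. Hence, there exists a bounded operator
\begin{equation}
\label{eq;Q}
 Q:L^s\longrightarrow W^{2,s},\qquad LQg-g\in\mathcal Z.
\end{equation}
It is compact as an operator $L^s\to C^1$.

\begin{lem}
\label{lem;weak}
Suppose that $F=f+\sum_if_i$ is a finite sum of forces. Let $\chi_{i,k}$ be uniformly bounded smooth functions on $Y$ which converge weakly to $1$ as $k\to\infty$. Then, there exist maps $u_k$, converging to $u$ in $C^1$, such that for large $k$
\[
 \tau(u_k)=f(u_k)+\sum_i\chi_{i,k}f_i(u_k)
\]
holds outside a compact subset of $Z_0$.
\end{lem}
\pf
We set $\hat f_i(V):=(d\exp_u)_V^{-1}f_i(\exp_uV)$ and $T_{i,k}V:=Q((\chi_{i,k}-1)V)$. Because $Q$ is compact and the unit ball of $C^1$ is precompact in $C^0$, the operators $T_{i,k}:C^1\to C^1$ converge to $0$ in norm. Hence, for large $k$,
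\[
 V\longmapsto-Q\cN(V)+\sum_iT_{i,k}\hat f_i(V)
\]
is a contraction of a small ball in $C^1$, and its fixed point $V_k$ converges to $0$. The map $u_k=\exp_uV_k$ satisfies the desired equation up to an element of $\mathcal Z$. It is smooth by the elliptic regularity.
\qed

\subsection{Removable vector fields}

\subsubsection{Definition and reduction to balls}

A {\em configuration} $(Y,W,Z,f,u)$ consists of the following.
\begin{itemize}
\item A manifold $Y$ as in \S\ref{ss;perturbation}, and open subsets $\emptyset\neq Z\subset W\subset Y$ such that $W$ is connected.
\item A force $f$ which vanishes on $W\times N$.
\item A map $u:Y\to N$ whose {\em defect} $f(u)-\tau(u)$ is supported in $W$.
\end{itemize}
It is called {\em solvable} if, for any $\epsilon>0$, there exists a homotopy, $\epsilon$-small on $Y\setminus W$, from $u$ to a map $u'$ whose defect $f(u')-\tau(u')$ is supported in $Z$.

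\begin{df}
A vector field $\Xi$ on an open subset $U\subset N$ is called removable if any configuration with the following property is solvable: $u(W)\subset U$, and the defect is $a\,\Xi(u)+\theta_0$, where $0\leq a\in C_c^{\infty}(W)$ and $\supp\theta_0\subset Z$.
\end{df}

Such a configuration is called {\em elementary of type $\Xi$} if $\theta_0=0$, and if there exists a ball $D\subset W$ such that $\supp a\subset D^{\circ}$ and that $Z$ meets both $D^{\circ}$ and $Y\setminus D$.

\begin{lem}
\label{lem;split}
Let $\Xi_1,\ldots,\Xi_l$ be vector fields on $U$. Suppose that all the elementary configurations of these types are solvable. Then, a configuration is solvable if $u(W)\subset U$ and the defect is $\sum a_i\Xi_i(u)+\theta_0$, where $0\leq a_i\in C_c^{\infty}(W)$ and $\supp\theta_0\subset Z$.

In particular, removability can be checked on elementary configurations, and a linear combination of removable vector fields with non-negative smooth coefficients is removable.
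\end{lem}
\pf
We set $f_i:=-a_i\Xi_i$, and we take a force $f_0$ supported over $\supp\theta_0$ such that $f_0(u)=-\theta_0$. We take a ball $B_0\subset Z$, and a connected open subset $W'\Subset W$ which contains $B_0$, $\supp\theta_0$ and all $\supp a_i$.

For each $k$, we cover $Y\setminus B_0$, up to volume $1/k$, by finitely many disjoint metric balls in $Y\setminus B_0$ of radius less than $1/k$. In each of them, say $B$, we place $l+1$ disjoint balls with labels $0,\ldots,l$, whose radii are a fixed fraction of the radius of $B$. On each labelled ball, we take a non-negative bump function whose integral is the volume of $B$. We can take them uniformly bounded. Let $\chi_{i,k}$ be the sum of the bump functions with label $i$ and of a cut-off function in $C_c^{\infty}(B_0^{\circ})$ which tends to $1$ on $B_0^{\circ}$. Then, $\chi_{i,k}\to1$ weakly.

We apply Lemma \ref{lem;weak} with $Z_0=B_0^{\circ}$, and we replace $u$ with $u_k$ for a large $k$. We still have $u(\overline{W'})\subset U$. The defect is now supported in the interiors of finitely many disjoint balls in $W'$. Some of them, including $B_0$, are contained in $Z$. On each of the others $A_1,\ldots,A_q$, the defect is a non-negative multiple of one $\Xi_i(u)$.

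The complement in $W'$ of finitely many disjoint balls, including $B_0$, is connected and meets $Z$. Hence, we can enlarge any one of the balls, keeping it disjoint from the others, so that its interior contains one more point of $Z$. By doing this twice for each $A_j$, we obtain balls $A_j\subset D_j\subset (D_j')^{\circ}$ such that the $D_j'\subset W'$ are disjoint, and that $Z$ meets both $D_j^{\circ}$ and $(D_j')^{\circ}\setminus D_j$. We set $W_j:=(D_j')^{\circ}$.

We treat $j=1,\ldots,q$ in turn. At the $j$-th step, we add to $f$ the forces $\chi_{i,k}f_i$ on $A_{j+1},\ldots,A_q$, and a force supported over $Z\setminus W_j$ which accounts for the rest of the tension outside $W_j$. We obtain an elementary configuration for $(W_j,Z\cap W_j)$, and we solve it. The map moves arbitrarily little outside $W_j$, and it satisfies the same equation there. Hence, we can proceed to the next step. At the end, the defect for the original $f$ is supported in $Z$.
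\qed

\subsubsection{Gluing}

Let us consider an elementary configuration of type $\Xi$ with the ball $D$. We define $\cF$ and $L$ by (\ref{eq;F}) for $F=f-a\Xi$. Let $R$ be a closed collar of $\partial D$ in $D$ which is disjoint from $\supp a$. The next lemma allows us to replace $u|_D$ with maps on which we have no control away from $R$.

\begin{lem}
\label{lem;glue}
We assume the following.
\begin{description}
\item[(G1)] If $LV=0$ on $D$ and $V|_{\partial D}=0$, then $V=0$ on $D$.
\item[(G2)] There exist $r_0,c>0$ and, for each $k$ and each section $b$ of $E|_{\partial D}$ with $\sup|b|<r_0$, a map $w_k[b]:D\to N$ which is harmonic on $R$ and equal to $\exp_ub$ on $\partial D$, such that
\[
 \lim_{k\to\infty}\sup_Rd(w_k[0],u)=0,\qquad
 \sup_Rd(w_k[b],w_k[b'])\leq c\sup|b-b'|.
\]
\end{description}
Then, there exist sections $V_k$ of $E$, converging uniformly to $0$, with the following property for large $k$. The map $u_k$ given by $w_k[V_k|_{\partial D}]$ on $D$ and by $\exp_uV_k$ on $Y\setminus D$ is smooth, and $\tau(u_k)=f(u_k)$ holds on $Y\setminus D$ outside a compact subset of $Z\setminus D$.
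\end{lem}
\pf
We take a cut-off function $\chi$ on $D$ which is $1$ near $\partial D$ and $0$ near $\overline{D\setminus R}$. Let $R'$ be the closure of $\{0<\chi<1\}$, and let $\mathcal G$ be the space of continuous sections of $E$ supported in $R'$, with the sup norm. After decreasing $r_0$, we have $w_k[b]=\exp_uS_k(b)$ on $R$ for large $k$. Both $S_k(b)$ and $0$ are solutions of $\cF=0$ on $R$. Hence, $\Theta_k(b):=\cF(\chi S_k(b))$ belongs to $\mathcal G$. By the interior estimates, the difference of two such solutions satisfies a linear elliptic system whose coefficients are uniformly bounded in $C^1$ near $R'$. Hence,
\begin{equation}
\label{eq;Theta}
 \|\Theta_k(0)\|\to0,\qquad\|\Theta_k(b)-\Theta_k(b')\|\leq C_1\sup|b-b'|,
\end{equation}
where $C_1$ is independent of $k$.

Let $Q$ be as in (\ref{eq;Q}) for $Z_0=Z\setminus D$. Let us observe that the sections $V$ on $Y$ with $\supp LV\subset Z_0$ have dense traces in $C^0(\partial D,E)$. By (G1), the Dirichlet problem for $L$ is uniquely solvable on slightly larger balls, with uniform estimates. Hence, the solutions of $LV=0$ near $D$ have dense traces. We apply Proposition \ref{prop;LM} to them on $Y\setminus\{z\}$ for some $z\in Z_0$, and we cut off near $z$. This proves the observation.

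The operator $\mathcal G\ni g\mapsto Qg|_{\partial D}\in C^0$ is compact. Hence, it is a norm limit of operators $g\mapsto\sum_j\ell_j(g)V^{(j)}|_{\partial D}$ of finite rank with $\supp LV^{(j)}\subset Z_0$. For a suitable one of them, $Q'g:=Qg-\sum_j\ell_j(g)V^{(j)}$ satisfies
\[
 \sup_{\partial D}|Q'g|\leq(4C_1)^{-1}\|g\|,\qquad LQ'g-g\in C_c^{\infty}(Z_0,E).
\]
By the implicit function theorem in $C^1$, the equation $V=Q'g-Q\cN(V)$ has a small solution $V(g)$ for small $g\in\mathcal G$, and the derivative of $g\mapsto V(g)$ at $0$ is $Q'$. We have $\cF(V(g))=g$ outside a compact subset of $Z_0$. Because $g$ vanishes near $\partial D$, the section $b(g):=V(g)|_{\partial D}$ is smooth, and it tends to $0$ in $C^3$ as $g\to0$. Near $0$, the map $g\mapsto b(g)$ is Lipschitz with constant $(2C_1)^{-1}$ for the sup norms. By (\ref{eq;Theta}), $g\mapsto\Theta_k(b(g))$ is a contraction of a small ball of $\mathcal G$ for large $k$. Its fixed point $g_k$ is smooth and converges to $0$.

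We set $V_k:=V(g_k)$. On $D$, the sections $V_k$ and $\chi S_k(b(g_k))$ solve $\cF=g_k$ with the same boundary values. Both converge to $0$ in $C^1(D)$, where we use the boundary estimate for the second. By (G1), their difference $V$ satisfies
\[
 \|V\|_{C^1(D)}\leq C\|LV\|_{C^0(D)}\leq o(1)\|V\|_{C^1(D)}.
\]
Hence, they are equal for large $k$. Thus, $\exp_uV_k=w_k[b(g_k)]$ near $\partial D$ in $D$.
\qed

\subsubsection{Concentration of a source on curves}
\label{sss;potential}

Let $G$ be the Green operator of $-\Delta$ on $D$ with the Dirichlet condition. Its kernel satisfies $G(x,y)\leq C\,d(x,y)^{2-m}$, and it has a lower bound of the same form near the diagonal of $D^{\circ}$. We fix $z\in Z\cap D^{\circ}$, and a ball $A\subset D^{\circ}$ whose interior contains $z$ and $\supp a$. From now on, we take the collar $R$ disjoint from $A$.

\begin{lem}
\label{lem;potential}
There exist continuous functions $P_k:D\to(-\infty,\infty]$ with the following properties.
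\begin{itemize}
\item $P_k(z)=\infty$ and $P_k|_{\partial D}=0$. On $\{P_k<\infty\}$, the function $P_k$ is smooth and $\Delta P_k=a$.
\item $P_k\to0$ in $W^{1,1}(D)$, and in $C^1$ on compact subsets of $D\setminus A$. Moreover, $\inf P_k\to0$.
\item $\{P_k>t\}$ is connected for any $t>0$.
\end{itemize}
\end{lem}
\pf
We approximate the measure $a\,dx$ weakly by non-negative measures with finite support in $A^{\circ}$. We join each atom to $z$ by an arc in $A$, using at least one arc, and we add a small positive multiple of the arc length. We obtain measures $\mu_k\to a\,dx$ whose supports $\Sigma_k\ni z$ are connected. We set $P_k:=G\mu_k-Ga$. Because $m\geq3$, we have $P_k=\infty$ exactly on $\Sigma_k$. The continuity at $\Sigma_k$ follows from the lower semicontinuity.

The map $y\mapsto G(\cdot,y)$ is continuous from $A$ to $W^{1,1}(D)$, and to $C^1$ of any compact subset of $D\setminus A$. This gives the convergence of $P_k$. The kernel $G_T:=\min(G,T)$ is continuous on $D\times A$. Hence, $P_k\geq G_T\mu_k-Ga$, and the right hand side converges uniformly to $G_Ta-Ga$. The latter is uniformly small for large $T$. Hence, $\inf P_k\to0$.

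If a component of $\{P_k>t\}$ does not contain $\Sigma_k$, then $P_k$ is subharmonic on it with boundary value $t$. This is impossible.
\qed

\subsection{Removal near a negative line}
\label{ss;removal}

Let $\gamma$ be a negative line. Let $U\subset N_{\gamma}^{\circ}$ be an open subset on which the local isometry $N_{\gamma}\to N$ is injective. We identify $U$ with its image.

\begin{prop}
\label{prop;removal}
For any point $q$ of $\gamma\subset N_{\gamma}$, the vector field $\Xi(p)=\log_pq$ on $U$ is removable.
\end{prop}

We may assume that $q=\gamma(0)$. We consider an elementary configuration of type $\Xi$, and we regard $u|_D$ as a map to $N_{\gamma}^{\circ}$. It satisfies $\tau(u)=-a\,\Xi(u)$. The curvature is negative, and $\nabla\Xi=-\Hess d(\cdot,q)^2/2\leq0$. Hence, $\int_D\langle LV,V\rangle\leq-\int_D|\nabla V|^2$ if $V|_{\partial D}=0$, and (G1) holds. We shall construct the maps in (G2).

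\subsubsection{The model maps}

We set $\sigma(x,t):=\exp_{u(x)}(t\,\Xi(u(x)))$. It takes values in $N_{\gamma}^{\circ}$ for $-t_0\leq t\leq1$ if $t_0>0$ is small, and $\sigma(x,1)=q$. For any function $\phi$, we have
\begin{equation}
\label{eq;sigma}
 \tau\bigl(\sigma(\cdot,\phi)\bigr)=
 \Bigl(\tau\bigl(\sigma(\cdot,t)\bigr)+2\nabla_{\nabla\phi}\partial_t\sigma+(\Delta\phi)\,\partial_t\sigma\Bigr)\Big|_{t=\phi}.
\end{equation}
We take a regular value $c_k\in(1,1+1/k)$ of $P_k$. Then, $T_k:=\{P_k\geq c_k\}$ is a connected compact domain in $D^{\circ}$ with smooth boundary. For large $k$, it is disjoint from $R$, and $v_k:=\sigma(\cdot,P_k/c_k)$ is defined on $D\setminus T_k^{\circ}$. We have $v_k=u$ on $\partial D$ and $v_k=q$ on $\partial T_k$. Because $\tau(\sigma(\cdot,t))+a\,\partial_t\sigma$ vanishes at $t=0$, (\ref{eq;sigma}) implies
\[
 |\tau(v_k)|\leq C\bigl(|P_k|+|\nabla P_k|+1/k\bigr).
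\]
Let $e_k$ be the function $|\tau(v_k)|$ extended by $0$ on $T_k$. By Lemma \ref{lem;potential}, $e_k\to0$ in $L^1(D)$, and uniformly near $R$. Hence,
\begin{equation}
\label{eq;ek}
 \sup_RGe_k\to0,\qquad\sup_Rd(v_k,u)\to0.
\end{equation}

We fix a large $k$, and we set $T:=T_k$. We take a ball $B\subset T^{\circ}\cap Z$. Let $\nu$ be the outward unit normal of $T$. We have the function $\zeta:=\partial_{\nu}v_k$ on $\partial T$ with values in $T_qN_{\gamma}$, and we set $\zeta_0:=\langle\zeta,\gamma'(0)\rangle$.

\begin{lem}
\label{lem;H}
There exist functions $H_j$ on $T$, which vanish on $\partial T$ and are harmonic on $T\setminus B^{\circ}$, such that $\partial_{\nu}H_j\to\zeta_0$ in $L^2(\partial T)$, and that $|\nabla H_j|\to\infty$ in measure on $T\setminus B$.
\end{lem}
\pf
By using harmonic coordinates and the Vitali covering theorem, we take a finite union $T'$ of disjoint balls in $T^{\circ}\setminus B$, which covers $T\setminus B$ up to volume $1/j$, and a harmonic function $h$ near $T'$ with $|\nabla h|>2j$. Let $G_T$ now denote the Green operator of $T$. It is enough to show that $(\zeta_0,h)$ lies in the closure of
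\[
 \bigl\{(\partial_{\nu}G_Tg,\,G_Tg|_{T'})\,\big|\,g\in C_c^{\infty}(B^{\circ})\bigr\}\subset L^2(\partial T)\oplus L^2(T'),
\]
because the $L^2$-convergence of harmonic functions implies the local $C^1$-convergence.

Let $(\alpha_1,\alpha_2)$ be orthogonal to this space. Let $y$ be $G_T\alpha_2$ minus the Poisson integral of $\alpha_1$. By Green's formula, $\int gy=0$ for any $g\in C_c^{\infty}(B^{\circ})$. Hence, $y$ vanishes on $B$. It is harmonic on the connected set $T^{\circ}\setminus T'$, and hence it vanishes there. Therefore, $\alpha_1=0$, and $y$ is an $H^2$-function supported in $T'$ with $-\Delta y=\alpha_2$. We obtain $\int\alpha_2h=-\int y\Delta h=0$.
\qed

We set $\Omega:=D\setminus B^{\circ}$. Let $v^j:\Omega\to N_{\gamma}^{\circ}$ be the continuous piecewise smooth map given by $v_k$ outside $T$ and by $\gamma\circ H_j$ on $T\setminus B^{\circ}$. It is harmonic on $T\setminus B^{\circ}$. Its normal derivative jumps by $\zeta-(\partial_{\nu}H_j)\gamma'(0)$ along $\partial T$. The component of this jump normal to $\gamma$ is not small. We shall see that it has no effect in the limit.

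\subsubsection{Comparison with the solutions of the Dirichlet problem}

Let $w^j:\Omega\to N_{\gamma}^{\circ}$ be the harmonic map equal to $v^j$ on $\partial\Omega$. We set $\rho_j:=d(v^j,w^j)$, $\psi_j:=\psi(w^j)$ and $\lambda_j:=|\zeta_0-\partial_{\nu}H_j|$. Let $dS$ be the surface measure of $\partial T$. We apply Lemma \ref{lem;distance} on both sides of $\partial T$, and we include the jump of the normal derivative of $\rho_j^2$. We obtain the following inequality of distributions:
\begin{equation}
\label{eq;key}
 \tfrac12\Delta\rho_j^2\geq|\nabla\rho_j|^2+1_{T}\,\omega(\rho_j)\psi_j^2|\nabla H_j|^2-\rho_je_k-\bigl(|\zeta|\psi_j+\lambda_j\rho_j\bigr)dS.
\end{equation}

\begin{lem}
\label{lem;pin}
As $j\to\infty$, we have $\psi_j\to0$ in $L^2(\partial T)$.
\end{lem}
\pf
We integrate (\ref{eq;key}) over $\Omega$. The integral of the left hand side is $0$, because $\rho_j$ is Lipschitz and vanishes on $\partial\Omega$. Because $\psi_j\leq r$ and $\lambda_j$ is bounded in $L^2(\partial T)$, the trace inequality and the Poincar\'e inequality give
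\[
 \int_{\Omega}|\nabla\rho_j|^2+\int_{T\setminus B}\omega(\rho_j)\psi_j^2|\nabla H_j|^2\leq C\bigl(1+\|\nabla\rho_j\|_{L^2}\bigr),
\]
where $C$ is independent of $j$. Hence, both terms on the left are bounded, and $\rho_j$ is bounded in $L^2$. Because $|\nabla H_j|\to\infty$ in measure, $\psi_j\to0$ in measure on $T\setminus B$.

The functions $\psi_j$ are subharmonic with $0\leq\psi_j\leq r$. By the Caccioppoli inequality, they are bounded in $H^1$ near $\partial T$. Hence, they converge weakly to $0$ in $H^1$ of a collar of $\partial T$ in $T$. The claim follows from the compactness of the trace map.
\qed

For $\epsilon>0$, we set $\hat\rho:=(\rho_j^2+\epsilon^2)^{1/2}$. We have $\hat\rho\,\Delta\hat\rho\geq\frac12\Delta\rho_j^2-|\nabla\rho_j|^2$. Hence, (\ref{eq;key}) implies
\[
 \Delta\hat\rho\geq-e_k-\bigl(\epsilon^{-1}|\zeta|\psi_j+\lambda_j\bigr)dS,
 \qquad\hat\rho|_{\partial\Omega}=\epsilon.
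\]
By the maximum principle, $\rho_j\leq\epsilon+Ge_k+G\bigl((\epsilon^{-1}|\zeta|\psi_j+\lambda_j)dS\bigr)$ on $\Omega$. By Lemmas \ref{lem;H} and \ref{lem;pin}, the last term converges to $0$ uniformly on $R$ as $j\to\infty$. Hence, we can choose $j=j(k)$ such that
\begin{equation}
\label{eq;rho}
 \sup_R\rho_{j(k)}\leq\sup_RGe_k+1/k.
\end{equation}

\subsubsection{Proof of Proposition \ref{prop;removal}}

Let $w_k[b]$ be the harmonic map $\Omega\to N_{\gamma}^{\circ}$ equal to $\exp_ub$ on $\partial D$ and to $\gamma\circ H_{j(k)}$ on $\partial B$. We extend it over $B$ as a smooth map to $N_{\gamma}^{\circ}$, and we project it to $N$. Then, (G2) follows from (\ref{eq;ek}), (\ref{eq;rho}) and Proposition \ref{prop;Dirichlet}. Let $u_k$ be as in Lemma \ref{lem;glue}. It is harmonic on $D\setminus B$, and hence its defect is supported in $Z$. The homotopy $\exp_u(tV_k)$ on $Y\setminus D^{\circ}$ extends to a homotopy from $u$ to $u_k$, because $N_{\gamma}$ is contractible. Thus, the configuration is solvable.
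\qed

\subsection{Transport along geodesics}
\label{ss;transport}

\begin{prop}
\label{prop;transport}
Let $\Xi$ be a nowhere vanishing vector field on an open subset of $N$ such that $\nabla_{\Xi}\Xi=0$. Let $c:[0,t_1]\to N$ be an integral curve of $\Xi$. If $\Xi$ is removable near $c(t_1)$, then it is removable near $c(0)$.
\end{prop}

Each point of the curve is the origin of a coordinate system $\{|y|\leq r_1\}$ in which $\Xi$ is the first coordinate vector $\mathbf e$. Then,
\[
 \tau(w)=\Delta w+\cA(w),\qquad\cA(w):=\Gamma(w)(\nabla w,\nabla w),\qquad\Gamma(y)(\mathbf e,\mathbf e)=0,
\]
where $\Gamma$ denotes the Christoffel symbols. By the compactness of the curve, we can choose $r_1$, and a bound $\Lambda$ for the norm and the Lipschitz constant of $\Gamma$, independently of the point. We set $\varrho:=\min\{r_1/2,\,1,\,(12\Lambda)^{-1}\}$. It is enough to prove the following for $0<\delta\leq\varrho/20$: if $\Xi$ is removable near $\delta\mathbf e$, then it is removable near $0$.

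\subsubsection{The Dirichlet problem with small data}

For $\real^n$-valued functions on a ball $D$, we set
\[
 \|g\|_*:=\sup_DG|g|,\qquad\|w\|_X:=\sup_D|w|+\bigl\||\nabla w|^2\bigr\|_*^{1/2}.
\]
We have $\sup|w|\leq\sup_{\partial D}|w|+\|\Delta w\|_*$. By applying $G$ to $2|\nabla w|^2=\Delta|w|^2-2w\cdot\Delta w$, we obtain
\begin{equation}
\label{eq;grad}
 2\bigl\||\nabla w|^2\bigr\|_*\leq\sup_{\partial D}|w|^2+2\sup_D|w|\cdot\|\Delta w\|_*.
\end{equation}
Hence, we have the following inequality, whose constant is independent of $D$:
\begin{equation}
\label{eq;X}
 \|w\|_X\leq2\bigl(\sup_{\partial D}|w|+\|\Delta w\|_*\bigr).
\end{equation}
Suppose that $\|w\|_X,\|w'\|_X\leq\varrho$. By the Cauchy-Schwarz inequality,
\begin{equation}
\label{eq;A}
 \|\cA(w)-\cA(w')\|_*\leq\Lambda(\varrho^2+2\varrho)\|w-w'\|_X\leq\tfrac14\|w-w'\|_X.
\end{equation}
Together with (\ref{eq;X}), it implies
\begin{equation}
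\label{eq;stable}
 \|w-w'\|_X\leq4\bigl(\sup_{\partial D}|w-w'|+\|\tau(w)-\tau(w')\|_*\bigr).
\end{equation}

\begin{lem}
\label{lem;small}
Let $h$ and $g$ be $\real^n$-valued functions on $D$ such that $\Delta h=0$ and $\sup|h|+\|g\|_*\leq\varrho/4$. Then, there exists $w$ such that $\tau(w)=-g$, $w|_{\partial D}=h|_{\partial D}$ and $\|w\|_X\leq\varrho$.
\end{lem}
\pf
By (\ref{eq;X}) and (\ref{eq;A}), $w\mapsto w^+:=h+G(\cA(w)+g)$ preserves the set of smooth $w$ with $\|w\|_X\leq\varrho$, and it is a contraction. The iterates of $0$ converge uniformly and in $H^1_{\rm loc}(D^{\circ})$. They are bounded in $H^1(D)$, because
\[
 \int|\nabla w^+|^2\leq\int|\nabla h|^2+\frac{\varrho}{2}\Bigl(\Lambda\int|\nabla w|^2+\int|g|\Bigr).
\]
Hence, the limit is a continuous $H^1$-solution, and it is smooth.
\qed

\subsubsection{Proof of Proposition \ref{prop;transport}}

We take $0<\eta\leq\delta/4$ such that $\Xi$ is removable on $U':=\{|y-\delta\mathbf e|<4\eta\}$. We shall prove that it is removable on $U:=\{|y|<\eta\}$. Let us consider an elementary configuration. On $D$, we have $|u|<\eta$ and $\Delta u+\cA(u)=-a\mathbf e$.

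We set $I:=\||\nabla u|^2\|_*$. The first component of the equation gives $\|a\|_*\leq2\eta+\Lambda I$, because $a\geq0$. Hence, $\|\Delta u\|_*\leq2\eta+2\Lambda I$. By (\ref{eq;grad}) and $4\Lambda\eta\leq1$, we obtain $I\leq5\eta^2$. Therefore,
\[
 \|u\|_X\leq4\eta,\qquad\|a\|_*\leq4\eta.
\]
In the coordinates, $L$ is the sum of $\Delta$ and the derivative of $\cA$ at $u$. Hence, (G1) follows from (\ref{eq;X}) and (\ref{eq;A}).

We take a smooth concave non-decreasing function $\beta$ such that $\beta(t)=t$ for $t\leq\delta-\eta$ and $\beta(t)=\delta$ for $t\geq\delta+\eta$. With $P_k$ as in Lemma \ref{lem;potential}, we set
\[
 \phi_k:=\beta(P_k),\qquad v_k:=u+\phi_k\mathbf e,\qquad W_k:=\{P_k>\delta-2\eta\},
\]
\[
 a_k:=a-\Delta\phi_k=\bigl(1-\beta'(P_k)\bigr)a-\beta''(P_k)|\nabla P_k|^2.
\]
The function $\phi_k$ is smooth on $D$, because it is constant near $\{P_k=\infty\}$. The open set $W_k$ is connected and contains $z$, and it is disjoint from $R$ for large $k$. We have $0\leq a_k\in C_c^{\infty}(W_k)$, and $|v_k-\delta\mathbf e|\leq3\eta$ on $W_k$. Because $Ga_k=Ga+\phi_k$, we obtain
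\[
 \|a_k\|_*\leq2\delta,\qquad\|\phi_k\|_X\leq6\delta,\qquad\|v_k\|_X\leq7\delta<\varrho.
\]

Let us estimate the error $e_k:=\tau(v_k)+a_k\mathbf e=\cA(v_k)-\cA(u)$. It has no term quadratic in $\nabla\phi_k$, because $\Gamma(\mathbf e,\mathbf e)=0$. Hence,
\[
 |e_k|\leq C\bigl(|\phi_k|+|\nabla\phi_k|\bigr),
\]
where $C$ is independent of $k$. Thus, $\||e_k|^2\|_*$ is bounded, and $e_k\to0$ in $L^1$ by Lemma \ref{lem;potential}. For any $T>0$, we have
\[
 (G|e_k|)(x)\leq T\|e_k\|_{L^1}+\Bigl(\int_{G(x,\cdot)>T}G(x,\cdot)\Bigr)^{1/2}\bigl\||e_k|^2\bigr\|_*^{1/2}.
\]
The integral tends to $0$ as $T\to\infty$, uniformly in $x$. Hence, $\|e_k\|_*\to0$.

For small $b$, let $w_k[b]$ be the solution of $\tau(w)=-a_k\mathbf e$ with the boundary values $\exp_ub$ given by Lemma \ref{lem;small}. By (\ref{eq;stable}), it is Lipschitz in $b$ uniformly in $k$, and $\sup_D|w_k[0]-v_k|\to0$. Hence, (G2) holds. Let $u_k$ be as in Lemma \ref{lem;glue}. It is homotopic to $u$ by a homotopy which is small on $Y\setminus D$, and $\sup_D|u_k-v_k|\to0$. In particular, $u_k(W_k)\subset U'$ for large $k$.

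The defect of $u_k$ is the sum of $a_k\Xi(u_k)$ and a section supported in $Z\setminus D$. We absorb the latter by adding to $f$ a force supported over $Z\setminus D$. We obtain a configuration for $(W_k,Z\cap W_k)$, which is solvable because $\Xi$ is removable on $U'$. Its solutions solve the original configuration.
\qed

\subsection{The cones of removable directions}
\label{ss;cones}

For $p\in N$, let $\cC_p\subset T_pN$ be the convex cone generated by the vectors $\Xi(p)$, where $\Xi$ is removable near $p$. Let $O\subset TN$ be the union of the interiors of $\cC_p$ in $T_pN$. We set
\[
 N_*:=\{p\in N\,|\,\cC_p=T_pN\}.
\]
Let $\Phi_t$ denote the geodesic flow on $TN$.

\begin{lem}
\label{lem;cone}
The following holds.
\begin{description}
\item[(a)] $O$ and $N_*$ are open. Any vector field $\Xi$ with $\Xi(p)\in O$ is removable near $p$.
\item[(b)] Any $p\in N_*$ has a neighbourhood $U$ such that all the configurations with $u(W)\subset U$ are solvable.
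\item[(c)] If $\Phi_t\xi\in O$ for some $t\geq0$, then $\xi\in O$.
\item[(d)] If $N\setminus N_*$ has finite volume, the closure $\overline O$ is invariant under $\Phi_t$ for all $t\in\real$.
\end{description}
\end{lem}
\pf
Let $\xi$ be an interior point of $\cC_p$. There exist vector fields $\Xi_i$, which are removable near $p$ and span $T_pN$, such that $\xi=\sum c_i\Xi_i(p)$ with all $c_i>0$. Then, any vector in $TN$ near $\xi$ is a combination of the $\Xi_i$ with positive coefficients, which can be chosen to depend smoothly on the vector. We obtain (a) from Lemma \ref{lem;split}.

If $p\in N_*$, we apply this to $\xi=0$. We obtain a relation $\sum c_i\Xi_i=0$ near $p$ with positive smooth functions $c_i$. Any defect can be written as $\sum a_i\Xi_i(u)$ with $a_i\in C_c^{\infty}(W)$. We can make $a_i\geq0$ by adding the relation multiplied by a large compactly supported function. Hence, (b) follows from Lemma \ref{lem;split}.

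For (c), we may assume that $\xi\neq0$. By subdividing the geodesic, we may also assume that it is short. Then, it is an integral curve of $\Xi=|\xi|\nabla d(p',\cdot)$, where $p'$ is a point on its extension slightly before the starting point. By (a) and Proposition \ref{prop;transport}, $\xi$ belongs to the cone. The same holds for all the vectors near $\xi$, and hence $\xi\in O$.

For (d), it is enough to consider the unit tangent bundle $SN$. The set $B:=SN\setminus O$ has finite Liouville measure, and $\Phi_tB\subset B$ for $t\geq0$ by (c). Hence, $B\cap\Phi_tO=B\setminus\Phi_tB$ has measure zero. Because $\Phi_tO$ is open, it is contained in $\overline O$. Together with (c), we obtain (d).
\qed

\begin{lem}
\label{lem;frame}
Let $X_1,\ldots,X_n$ be a frame on a non-empty open subset $U\subset N$ such that $\pm X_i(p)\in\overline O$ for all $p\in U$ and all $i$. Then, $N_*\cap U\neq\emptyset$.
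\end{lem}
\pf
We use the sup norm of the coordinates with respect to the frame. For each $i$ and each sign, we consider the set of $p\in U$ such that $O\cap T_pN$ contains a vector at distance less than $1/(2n)$ from $\pm X_i(p)$. It is open and dense in $U$. Let $p$ be a common point of these $2n$ sets. Any non-zero linear form on $T_pN$ is negative on one of the $2n$ vectors. Hence, $\cC_p=T_pN$.
\qed

\begin{prop}
\label{prop;all}
If $N_*\neq\emptyset$ and $N\setminus N_*$ has finite volume, then $N_*=N$.
\end{prop}
\pf
Let $p\in N$. By the completeness, there exists $\xi\in T_pN$ with $\exp_p\xi\in N_*$. Let $\mathcal U\subset TN$ be a neighbourhood of $\xi$ such that $\Phi_1\mathcal U$ lies over $N_*$. By Lemma \ref{lem;cone}, we have $\mathcal U\subset O$ and $-\mathcal U=\Phi_1(-\Phi_1\mathcal U)\subset\overline O$. Any small neighbourhood of $p$ has a frame with values in $\mathcal U$. By Lemma \ref{lem;frame}, $N_*$ is dense in $N$.

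Hence, for any $p$, the vectors $\xi\in T_pN$ with $\exp_p\xi\in N_*$ are dense in a neighbourhood of $0$. They belong to $\cC_p$ by Lemma \ref{lem;cone} (c). A dense convex cone is the whole space.
\qed

\begin{prop}
\label{prop;assumption}
Under Assumption {\rm\ref{assumption;N}}, we have $N_*=N$.
\end{prop}
\pf
For a negative line $\gamma$, Proposition \ref{prop;removal} with $q=\gamma(\pm1)$ gives $\pm\gamma'(0)\in\cC_{\gamma(0)}$. In the case (II), we obtain $N_1\subset N_*$, and Proposition \ref{prop;all} applies.

In the case (I), it is enough to prove $N_*\neq\emptyset$. Let $\gamma$, $e$ and $s_i$ be as in Definition \ref{df;twisted}. Let $U$ be a small neighbourhood of $\gamma(0)$ in $N_{\gamma}$, and we set $X_i(p):=\log_p\gamma(s_i)$ on $U$. In a parallel frame along the curve $p=\exp(te)$, we have
\[
 s_i^{-1}X_i=\gamma'(0)+tJ'_{e,s_i}(0)+O(t^2).
\]
By the affine independence, $\det(X_1,\ldots,X_n)$ has a non-zero derivative of order $n-1$ at $\gamma(0)$. After shrinking $U$, this derivative is nowhere $0$. Hence, the $X_i$ form a frame on a dense open subset $U_1\subset U$.

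By Proposition \ref{prop;removal}, $\log_p\gamma(s)\in\cC_p$ for all $p\in U$ and $s\in\real$. For $p\in U_1$, the cone $\cC_p$ has non-empty interior, and hence $\cC_p\subset\overline O$. By the continuity,
\[
 \log_p\gamma(s)\in\overline O\qquad(p\in U,\ s\in\real).
\]
We apply $\Phi_1$ and Lemma \ref{lem;cone} (d). For any $s<0$, we obtain that $\overline O$ contains a conical neighbourhood of $-\gamma'(s)$ in $T_{\gamma(s)}N$. Because $\gamma$ is periodic in $N$, this holds for all $s$. Hence, $\log_{\gamma(s_i)}p\in\overline O$ for $p$ sufficiently close to $\gamma(0)$. By applying $\Phi_1$ again, we obtain $-X_i(p)\in\overline O$. Thus, we can apply Lemma \ref{lem;frame} on a non-empty open subset of $U_1$.
\qed

\subsection{Proof of Theorem \ref{thm;main}}
\label{ss;proof}

We first prove a version for closed manifolds.

\begin{lem}
\label{lem;closed}
Let $Y$ be as in {\rm\S\ref{ss;perturbation}}. Let $K\subsetneq Y$ be a compact domain with smooth boundary, which may be empty or disconnected. Let $Z\subset Y\setminus K$ be an open subset which meets each component of $Y\setminus K$. Let $u:Y\to N$ be harmonic near $K$. Then, for any $\epsilon>0$, there exists a homotopy, $\epsilon$-small on $K$, from $u$ to a map $u'$ with $\supp\tau(u')\subset Z$.
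\end{lem}
\pf
By Proposition \ref{prop;assumption}, $N$ is covered by open sets as in Lemma \ref{lem;cone} (b). We take a fine smooth triangulation of $(Y,K)$. Let $\sigma_1,\ldots,\sigma_l$ be the open $m$-simplices outside $K$. We may assume that $u(\overline{\sigma_i})$ is contained in such an open set $U_i$.

We take distinct points $z_i\in Z$ such that $z_i$ and $\sigma_i$ are in the same component of $Y\setminus K$. There exists an isotopy, compactly supported in $Y\setminus K$, from the identity to a diffeomorphism $\Psi$ with $\Psi(z_i)\in\sigma_i$. We replace $u$ with $u\circ\Psi$, and we set $W_i:=\Psi^{-1}(\sigma_i)$. These are disjoint connected open sets which meet $Z$. They cover $Y\setminus K$ up to measure zero, and $u(\overline{W_i})\subset U_i$.

We write $\tau(u)=f_1(u)$ for a force which vanishes over $K$. We apply Lemma \ref{lem;weak} with $f=0$, $Z_0=Z\cap W_1$, and cut-off functions supported in $K^{\circ}\cup\bigcup W_i$ which tend to $1$ almost everywhere. After this small change, $\tau(u)$ is supported in $\bigcup W_i$. For $i=1,\ldots,l$ in turn, we represent the tension outside $W_i$ by a force with the same support, and we solve the configuration for $(W_i,Z\cap W_i)$. Each step moves the map arbitrarily little outside $W_i$, and it does not enlarge the support of the tension there.
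\qed

Let us prove Theorem \ref{thm;main}. We take an exhaustion $K_0\subset K_1\subset\cdots$ of $M$ by Runge compact domains with smooth boundary, such that $K\subset K_0$, $K_j\subset K_{j+1}^{\circ}$, and that $u_0$ is harmonic near $K_0$. We may assume that $u_0$ is smooth.

Suppose that we have a map $u_j:M\to N$ which is harmonic near $K_j$. Let $Y$ be the double of a connected compact domain whose interior contains $K_{j+1}$. We extend the metric and $u_j$ from a neighbourhood of $K_{j+1}$ to $Y$. Because $K_j$ is Runge, $Z:=Y\setminus K_{j+1}$ meets each component of $Y\setminus K_j$. We apply Lemma \ref{lem;closed}, and we cut off the parameter of the homotopy outside a neighbourhood of $K_{j+1}$. After smoothing away from $K_{j+1}$, we obtain a map $u_{j+1}:M\to N$ which is harmonic near $K_{j+1}$, and a homotopy from $u_j$ to $u_{j+1}$ which is $2^{-j-2}\epsilon$-small on $K_j$.

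Because $N$ is complete, $u_j$ converges locally uniformly to a map $u$, which is harmonic. We have $d(u,u_0)<\epsilon$ on $K$. The concatenation of the homotopies also converges locally uniformly, and it gives a homotopy from $u_0$ to $u$ on the whole of $M$.
\qed

\section{Examples}
\label{section;examples}

\subsection{Metrics on closed manifolds}

Let $N$ be a connected closed manifold of dimension $n\geq2$. Let $\cM$ be the set of smooth Riemannian metrics of $N$. Let $\cM_-$ (resp. $\cM_{\rm tw}$) be the subset of the metrics which have a negative (resp. twisted negative) closed geodesic.

\begin{prop}
\label{prop;metrics}
The following holds.
\begin{itemize}
\item $\cM_-$ and $\cM_{\rm tw}$ are open in the $C^2$-topology.
\item $\cM_{\rm tw}$ is dense in $\cM_-$ in the $C^{\infty}$-topology. If $n=2$, they are equal.
\item $\cM_-$ is dense in $\cM$ in the $C^1$-topology.
\end{itemize}
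\end{prop}
\pf
A negative closed geodesic has no non-zero periodic normal Jacobi field. Hence, it persists under a $C^2$-small change of the metric, and it remains negative. It is twisted if a determinant is non-zero, and this determinant depends continuously on the curvature along the geodesic. We obtain the first claim.

Let $\gamma$ be a prime negative closed geodesic for $g$. We choose the origin and $\epsilon>0$ such that $\gamma([-\epsilon,2\epsilon])$ is an embedded arc which contains no self-intersection point of $\gamma$. Let $(t,y)$ be Fermi coordinates along this arc, and let $\mathsf R(t)$ be the symmetric matrix in the Jacobi equation $J''+\mathsf RJ=0$. We take symmetric matrices $\mathsf R_1(t)$ which are equal to $-\diag(1,2^2,\ldots,(n-1)^2)$ on $[0,\epsilon]$, and to $\mathsf R(t)$ near the ends of the arc. With a cut-off function $\chi$ equal to $1$ near $y=0$, we set
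\[
 g_{\lambda}:=g-\lambda\,\chi(y)\bigl\langle(\mathsf R_1-\mathsf R)(t)y,y\bigr\rangle\,dt^2.
\]
For small $\lambda$, $\gamma$ is a negative closed geodesic for $g_{\lambda}$, and the matrix of its Jacobi equation is $(1-\lambda)\mathsf R+\lambda\mathsf R_1$. This matrix is negative definite on $[0,\epsilon]$ for all $0\leq\lambda\leq1$. For $\lambda=1$ and $e=(1,\ldots,1)$, we have
\[
 J'_{e,s}(0)=-\bigl(\coth s,\,2\coth2s,\,\ldots,\,(n-1)\coth(n-1)s\bigr).
\]
The functions $1,\coth s,\ldots,\coth(n-1)s$ are linearly independent, as their complex poles show. Hence, the determinant is non-zero at $\lambda=1$ for suitable $s_1,\ldots,s_n\in(0,\epsilon]$. It is real analytic in $\lambda\in[0,1]$. Hence, it is non-zero for all small $\lambda>0$. We obtain the second claim.

Let $g\in\cM$. If $n=2$, it has a simple closed geodesic. If $n\geq3$, it has a closed geodesic by the theorem of Lyusternik-Fet. We approximate it by an embedded curve $\gamma$ whose curvature vector $\kappa$ is small. Let $y$ denote the normal coordinate, and we set $\varphi:=\langle\kappa,y\rangle\chi(y/\eta)$ for a small $\eta>0$. Then, $\varphi$ is small in $C^1$, and $\gamma$ is a geodesic for $e^{2\varphi}g$. Hence, we may assume that $g$ has a simple closed geodesic $\gamma$.

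We now set $\varphi:=\lambda|y|^2\chi(y/\eta)$. The curve $\gamma$ is still a geodesic for $e^{2\varphi}g$. At a point of $\gamma$, the sectional curvature of a plane decreases by the trace of $\Hess\varphi$ on the plane. This trace is at least $2\lambda$, because the plane contains a unit vector normal to $\gamma$. Hence, $\gamma$ is negative if $\lambda$ is large, independently of $\eta$. As $\eta\to0$, we have $\varphi\to0$ in $C^1$.
\qed

\begin{cor}
\label{cor;dense}
The set $\cM_{\rm tw}$ is $C^2$-open and $C^1$-dense in $\cM$, and the conclusion of Theorem {\rm\ref{thm;main}} holds for any metric in it.
\end{cor}

\subsection{Conformally compact manifolds}

Let $(\overline N,\bar g)$ be a connected compact Riemannian manifold with non-empty boundary, of dimension $n\geq2$. Let $x\geq0$ be a defining function of the boundary. The interior $N$ with the complete metric $g=x^{-2}\bar g$ is called conformally compact. There is no condition on its topology, or on its curvature in a compact part.

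\begin{prop}
\label{prop;cc}
$(N,g)$ satisfies Assumption {\rm\ref{assumption;N} (II)}.
\end{prop}
\pf
The sectional curvatures of $g$ are $-|dx|^2_{\bar g}+O(x)$ (see \cite{Mazzeo}). We also have
\[
 \Hess_g(x^{-1})=x^{-1}|dx|_{\bar g}^2\,g-x^{-2}\Hess_{\bar g}x.
\]
Hence, for a small $\epsilon>0$, the curvature is pinched negative and $x^{-1}$ is strictly convex on $\{x<2\epsilon\}$. We set $N_1:=\{x<\epsilon\}$. Its complement is compact, and it has positive distance from $\{x\geq2\epsilon\}$.

Let $p\in N_1$, and let $\xi_0\in T_pN$ be a unit vector with $dx(\xi_0)=0$. Along its geodesic, $x^{-1}$ has a strict minimum at $p$. For any unit vector $\xi\in T_pN$ near $\xi_0$, the geodesic of $\xi$ stays in $N_1$ for $|t|\leq1$, and $x^{-1}$ is increasing at $t=1$ and decreasing at $t=-1$. By the convexity, it stays in $N_1$ for all $t$. Hence, it is a negative line. Such vectors $\xi$ span $T_pN$.
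\qed

\subsection{Some concrete homotopy classes}

Let $N$ be a surface of revolution diffeomorphic to $S^2$, whose radius has a non-degenerate positive local minimum. The corresponding parallel is a negative closed geodesic. Hence, Theorem \ref{thm;main} gives the following harmonic maps, for any metric of the source.
\begin{itemize}
\item A harmonic map $T^2\times\real\to N$ of degree one on the slices. The torus itself has no harmonic map of degree one to $N$ by \cite{EW}.
\item A harmonic map $S^3\times\real\to N$ with any Hopf invariant.
\item A harmonic map $\real^3\setminus S\to N$ with any prescribed degrees around the points of a closed discrete subset $S$.
\end{itemize}

More generally, let $N$ be any manifold satisfying Assumption \ref{assumption;N}, and let $Y$ be a connected closed Riemannian manifold with $\dim Y\geq3$. For any point $y\in Y$, any continuous map $Y\to N$ is homotopic on $Y\setminus\{y\}$ to a harmonic map. Thus, for these targets, the obstructions to the problem of Eells and Sampson disappear once a single point is removed from the source.

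\end{document}
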